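# The Additive Divisor Problem for Divisor Functions of Arbitrary Orders

Claude

*Autonomous unpublished manuscript*

The additive divisor problem asks for an asymptotic formula for $\sum_{n\le x}d_k(n)d_l(n+h)$. Ingham [7] solved it for $k=l=2$, Hooley [6] for $k=3$, $l=2$, and Linnik [10] for $l=2$ and every $k$. In these cases the spectral theory of Kloosterman sums now gives power-saving error terms [2], [18]. When both $k$ and $l$ exceed $2$, the main term has long been conjectured (see [1], [14]). Upper and lower bounds of the right order are known [13], [14], and so is the formula for almost all $h$ in a short range [12]. To my knowledge, however, it has not been proved for a single such triple $(k,l,h)$. This paper proves it for all $k$, $l$ and $h$. The error term, stated in Section 8, saves a small power of $\log x$; the lower order terms of the conjecture are not obtained.

**Convention.** The integers $k,l\ge2$ and $h\ge1$ are fixed, $x$ is large, and $L=\log x$. The letter $C$ denotes a constant depending only on $k,l$, not always the same. Implied constants may depend on $k,l,h$ and on the constants $A,J,\varepsilon$ below. A quantity is *negligible* if it is $O(xL^{-A})$ for every $A$. We write $e(\theta)=\exp(2\pi i\theta)$, and $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$. For a sequence $\varphi$ we put $\hat\varphi(\theta)=\sum\varphi(n)e(n\theta)$ and denote its norms by $\|\varphi\|_2$, $\|\varphi\|_4$.

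**1.** We fix the parameters and collect the tools. Put

$$\eta=\tfrac1{60},\quad y=\exp(L^{\eta}),\quad W=\exp(L^{4\eta}),\quad z=\exp(L^{5\eta}),\quad H=\exp(L^{12\eta}).\tag{1.1}$$

Let $\mathcal R$ be the set of primes in $(\exp(L^{\eta/2}),y]$, and $\omega_{\mathcal R}(n)$ the number of them dividing $n$. An integer is *smooth* if all its prime factors are at most $z$, and *rough* if none is. We write $n=n^\flat n^\sharp$ with $n^\flat$ smooth and $n^\sharp$ rough.

For $K\le\max(k,l)$ and $Y\ge1$ we have the standard bounds

$$\sum_{n\le Y}d_K(n)^4\ll Y(\log 2Y)^C,\qquad \sum_{c>Y,\ c\ \mathrm{smooth}}\frac{d_K(c)}c\ll L^CY^{-1/\log z},\tag{1.2}$$

the second by Rankin's method. Hence, for fixed $\delta>0$, a set of $O(x\exp(-L^\delta))$ integers $m\le2x$ contributes negligibly to any sum whose terms are $O(L^Cd_k(m)d_l(m+h))$. This applies to the set where $m^\flat$ or $(m+h)^\flat$ exceeds $\exp(L^{1/2})$.

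Three results are quoted. First, if $\varphi_1,\varphi_2$ are multiplicative, with $0\le\varphi_1\le d_k$ and $0\le\varphi_2\le d_l$, then uniformly in these functions

$$\sum_{m\le2x}\varphi_1(m)\varphi_2(m+h)\ll xL^{\varepsilon}\exp\Big(\sum_{p\le x}\frac{\varphi_1(p)+\varphi_2(p)-2}p\Big).\tag{1.3}$$

This is a weak form of the Nair–Tenenbaum bound [13], [5]. Second, Richert's bound for the Hurwitz zeta-function, in the form of Theorem 1 of [3], gives

$$\zeta(\sigma+it,\alpha)-\alpha^{-\sigma-it}\ll|t|^{5(1-\sigma)^{3/2}}\log|t|\tag{1.4}$$

for $\frac12\le\sigma\le1$, $|t|\ge3$, $0<\alpha\le1$. Third, by Theorem 9.1 of [8],

$$\int_{-T}^T\Big|\sum_{n\le Y}a_nn^{-it}\Big|^2dt\ll(T+Y)\sum_{n\le Y}|a_n|^2.\tag{1.5}$$

We also need an expansion of Brun's type. Let $t_1,\dots,t_K$ be integers. Let $\Phi(n)$, with $|\Phi|\le1$, depend only on which of the congruences $n+t_i\equiv0\pmod p$, $p\in\mathcal R$, hold. Let $U$ be an integer with $K(\log L)^2\le U\le L^{1/2}$. Then

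$$\Phi=\Phi_0+\Phi_1,\qquad\sum_{n\le Y}|\Phi_1(n)|^2\ll Ye^{-2U}\quad(Y\ge x).\tag{1.6}$$

Here $\Phi_0$ is a linear combination of indicator functions of residue classes. Their moduli are at most $y^U$ and are composed of primes in $\mathcal R$, and the absolute values of the coefficients have sum at most $y^{2U}$.

To prove this, consider the distinct classes $-t_i\bmod p$, of which there are fewer than $Ky$, and let $\mathcal E(n)$ be the set of those containing $n$. Möbius inversion on subsets gives $\Phi(n)=\sum_{\mathcal T\subset\mathcal E(n)}c_{\mathcal T}$ with $|c_{\mathcal T}|\le2^{|\mathcal T|}$. The terms with $|\mathcal T|\le U$ form $\Phi_0$. With $E=|\mathcal E(n)|$ we have

$$|\Phi_1(n)|\le3^{U+1}\binom E{U+1},\qquad\binom E{U+1}^2\le\sum_{i=U+1}^{2U+2}3^i\binom Ei.$$

Distinct classes to the same prime are disjoint, so

$$\sum_{n\le Y}\binom{|\mathcal E(n)|}i\le Y\frac{(K\log L)^i}{i!}+(Ky)^i.$$

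For $U<i\le2U+2$ this is at most $Y(3/\log L)^i+x^{o(1)}$, and (1.6) follows.

**2.** We subtract from $d_l$ a model with the same distribution in progressions to smooth moduli. Put

$$\Pi=\prod_{p\le z}\Big(1-\frac1p\Big),\qquad\zeta_z(s)=\zeta(s)\prod_{p\le z}(1-p^{-s}),\qquad\mu_l=\frac{(\Pi L)^{l-1}}{(l-1)!},$$

and define the polynomial

$$\Lambda_l(\xi)=\Pi^{-1}\operatorname*{Res}_{s=1}\ \zeta_z(s)^le^{(s-1)\xi}.$$

The function $\Pi^{-1}(s-1)\zeta_z(s)$ equals $1$ at $s=1$ and is bounded for $|s-1|\le1/\log z$. Cauchy's inequalities therefore give

$$\Lambda_l(\xi)=\mu_l\big\{(\xi/L)^{l-1}+O(L^{5\eta-1})\big\}\qquad(0\le\xi\le2L).\tag{2.1}$$

Let $g_l(a)=d_l(a)-\Lambda_l(\log a)$, and write

$$d_l=M_l+G_l,\qquad M_l(n)=d_l(n^\flat)\Lambda_l(\log n^\sharp),\qquad G_l(n)=d_l(n^\flat)g_l(n^\sharp).\tag{2.2}$$

Then

$$G_l(n)\ll d_l(n)+\mu_ld_l(n^\flat)\ll L^Cd_l(n)\qquad(n\le x^2).\tag{2.3}$$

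Let $\tau$ be any function with $|\tau|\le d_l$, and let $f\le\exp(L^{1/2})$ be smooth. We claim that, for $Y\le3x$, $|t|\le x^{11/10}$ and any $n_0$,

$$\sum_{\substack{n\le Y\\ n\equiv n_0\ (f)}}\tau(n^\flat)g_l(n^\sharp)n^{-it}\ll x\exp(-\tfrac15L^{1-5\eta}).\tag{2.4}$$

Write $n=ca$ with $c=n^\flat$. The terms with $c>x^{1/4}$ are acceptable by (1.2). For any other $c$, since $a$ is prime to $f$, the sum over $a$ is at most $f$ times the largest absolute value of

$$\sum_{a\le Y/c,\ a\ \mathrm{rough}}g_l(a)\chi(a)a^{-it},\qquad\chi\bmod f.\tag{2.5}$$

Let $\mathcal L(s)=L(s,\chi)\prod_{p\le z}(1-\chi(p)p^{-s})$. The Dirichlet series of $g_l\chi$ over rough numbers is

$$\mathcal Z(s)=\mathcal L(s)^l-\Lambda_l(-d/ds)\mathcal L(s).$$

It is entire: for principal $\chi$ we have $\mathcal L=\zeta_z$, and the polar parts cancel by the choice of $\Lambda_l$.

By (1.4), together with the elementary bounds for $\sigma\ge1$ or $|t|\le3$, we have $\mathcal L(s)\ll\exp(L^{1-7\eta})$ when

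$$\operatorname{Re}s\ge1-2/\log z,\qquad|\operatorname{Im}s|\le x^3,\qquad|s-1|\ge1/(2\log z).$$

Cauchy's formula and the maximum principle then give $\mathcal Z(s)\ll\exp(CL^{1-7\eta})$ for $\operatorname{Re}s\ge1-1/\log z$, $|\operatorname{Im}s|\le x^2$. Apply Perron's formula, truncated at height $x$, and move to the line $\operatorname{Re}s=1-1/\log z$. The sum (2.5) is

$$\ll(x/c)^{1-1/\log z}\exp(CL^{1-7\eta})+x^{1/2}\ll(x/c)\exp(-\tfrac12L^{1-5\eta}).$$

Summing over $c$ proves (2.4). Everything in this section holds equally with $k$ in place of $l$.

**3.** We evaluate the contribution of $M_l$ and reduce that of $G_l$ to a bilinear estimate. In this section $m$ runs over $(x,2x]$.

If $x<n\le3x$ and $n^\flat\le\exp(L^{1/2})$, then (2.1) gives

$$M_l(n)=\mu_ld_l(n^\flat)\{1+O(L^{-1/2})\}.$$

Also $d_l(n^\flat)=\sum_{f\mid n^\flat}d_{l-1}(f)$, and we may restrict to $f\le\exp(L^{1/2})$ with a negligible error. Thus $\sum_mG_k(m)d_l((m+h)^\flat)$ is negligible by (2.4). It follows that, apart from a negligible term,

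$$\sum_md_k(m)M_l(m+h)=\{1+O(L^{-1/2})\}\mu_k\mu_l\sum_md_k(m^\flat)d_l((m+h)^\flat).$$

Open both divisor functions in the same way, count $m$ in residue classes, and complete the sums by (1.2). Up to a negligible term the last sum is $x\prod_{p\le z}\sigma_p$, where

$$\sigma_p=\sum_{\substack{i,j\ge0\\ p^{\min(i,j)}\mid h}}\frac{d_{k-1}(p^i)\,d_{l-1}(p^j)}{p^{\max(i,j)}}.$$

Since $\sigma_p=1+(k+l-2)/p+O(p^{-2})$, the constant

$$\mathfrak S_{k,l}(h)=\frac1{(k-1)!\,(l-1)!}\prod_p\Big(1-\frac1p\Big)^{k+l-2}\sigma_p\tag{3.1}$$

is finite and positive, and

$$\sum_md_k(m)M_l(m+h)=\mathfrak S_{k,l}(h)\,xL^{k+l-2}\{1+O(L^{-1/2})\}.\tag{3.2}$$

We now state the bilinear estimate. Let $\mathcal P_1\subset(P_1,2P_1]$ and $\mathcal P_2\subset(P_2,2P_2]$ be disjoint sets of primes, where

$$\exp(L^{10\eta})\le P_1,P_2\le H,\qquad B=P_1P_2.\tag{3.3}$$

The letters $b,b',b''$ denote products $p_1p_2$ with $p_i\in\mathcal P_i$. A positive integer up to $x^2$ has at most $L$ prime factors in $\mathcal P_1\cup\mathcal P_2$, hence at most $L^2$ divisors $b$. Put

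$$u(m)=G_l(m+h)\,\mathbf 1_{\omega_{\mathcal R}(m+h)=j}\,\mathbf 1_{x<m\le2x}.$$

We shall prove that *for every $A$ there is a $J$ such that*

$$\sum_a\Big|\sum_bu(ab)\Big|^2\ll BxL^{-A},\tag{3.4}$$

*uniformly for $J\le j\le2L$ and for all such $\mathcal P_1,\mathcal P_2$.* For $j>2L$ the function $u$ vanishes.

Let us see why this suffices. Let $\omega_1(m)$ and $\omega_2(m)$ count the prime factors of $m$ in $(\exp(L^{10\eta}),\exp(L^{11\eta})]$ and $(\exp(L^{11\eta}),H]$ respectively. We discard from $\sum_md_k(m)G_l(m+h)$ the terms with $\omega_1(m)\omega_2(m)=0$ or $\omega_{\mathcal R}(m+h)<J$. The indicator of the last condition is at most $4^{J-\omega_{\mathcal R}(m+h)}$. By (1.3), (2.3) and Mertens' theorem, the discarded terms contribute

$$\ll xL^{k+l-2+\varepsilon}\big(L^{-k\eta}+L^{-3l\eta/8}\big)\ll xL^{k+l-2-1/100}.$$

Unless $m$ is divisible by the square of a prime in one of the two ranges, which is a negligible case, we have

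$$d_k(m)\mathbf 1_{\omega_1(m)\omega_2(m)\ne0}=\sum_{m=p_1p_2a}\frac{k^2d_k(a)}{(1+\omega_1(a))(1+\omega_2(a))},$$

with $p_i$ in the $i$-th range. Split these ranges dyadically, fix $j$, and apply Cauchy's inequality in $a\le2x/B$. By (3.4) the remaining terms give $O(xL^{C-A/2})$. Taking $A$ large, we conclude from (3.4) that

$$\sum_md_k(m)G_l(m+h)\ll xL^{k+l-2-1/100}.\tag{3.5}$$

**4.** The cancellation in $G_l$ enters the proof of (3.4) only through the following estimate. With $\tau$ as in (2.4), put

$$u^*(m)=\tau((m+h)^\flat)\,g_l((m+h)^\sharp)\,\mathbf 1_{x<m\le2x}.$$

Then, for every real $\theta_0$ and all $\mathcal P_1,\mathcal P_2$ as above,

$$\int_{|\theta-\theta_0|\le1/B}\Big|\sum_b\sum_mu^*(m)e(bm\theta)\Big|^2d\theta\ll\frac{BxL^C}W.\tag{4.1}$$

Choose a reduced fraction $a/f$ with $f\le B/W$ and $|\theta_0-a/f|\le W/(fB)$.

Suppose first that $f>W$. Put $F(\theta)=\sum_{p_2}\sum_mu^*(m)e(p_2m\theta)$, so that $\int_0^1|F|^2\ll P_2xL^C$. By Cauchy's inequality in $p_1$ and a change of variable, the integral in (4.1) is at most

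$$\int_0^1|F(\xi)|^2\,\#\{p\in\mathcal P_1:\|p\theta_0-\xi\|\le2P_1/B\}\,d\xi.$$

As $p$ runs over an interval of length $f/2$, the points $p\theta_0$ are $1/(2f)$-spaced modulo $1$. The cardinality is therefore

$$\ll(P_1/f+1)(fP_1/B+1)\ll P_1/W,$$

and (4.1) follows.

Suppose next that $f\le W$. Split $p_1,p_2,m$ into classes modulo $f$, and let $w(n)$ be the coefficient of $e(n\theta)$ in one of the $f^3$ resulting sums. It is supported in $(Y,8Y]$, where $Y=Bx$. It suffices to prove

$$I:=\int_{|\beta|\le2W/B}|\hat w(\beta)|^2d\beta\ll YL^CW^{-7}.\tag{4.2}$$

By duality, $I^{1/2}=|\sum w(n)\varphi(n)|$ for some $\varphi$ of norm $1$ in $L^2(\mathbb R)$ whose Fourier transform is supported in $|\beta|\le2W/B$. Put $\varphi_1(\xi)=e^\xi\varphi(e^\xi)\psi(e^\xi/Y)$, where $\psi\in C_c^\infty(0,\infty)$ is fixed and equals $1$ on $[1,8]$. Then $\int|\varphi_1|^2\ll Y$ and $\int|\varphi_1'|^2\ll Y(Wx)^2$. Fourier inversion for $\varphi_1$ and Cauchy's inequality give

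$$I\ll Y\int_{-\infty}^\infty\frac{|A_1(t)A_2(t)V(t)|^2}{1+(t/(Wx))^2}\,dt.\tag{4.3}$$

Here $A_i(t)=\sum p_i^{-1-it}$ and $V(t)=\sum u^*(m)m^{-1-it}$, each sum being over its class modulo $f$.

We have $|A_i|\le1$, and $\int_{-T}^T|V|^2\ll(1+T/x)L^C$ by (1.5). Hence the range $|t|>x^{11/10}$, and the set where $|A_1(t)|\le W^{-4}$, contribute acceptably to (4.2).

To measure the remaining set, let $\nu$ be the least integer with $P_1^\nu\ge x^{11/10}$, so that $\nu\ll L^{1-10\eta}$. By (1.5), the integral of $|A_1|^{2\nu}$ over $|t|\le x^{11/10}$ is $O(2^\nu\nu!)$. The set thus has measure

$$\ll(2\nu W^8)^\nu\le\exp(CL^{1-6\eta}).$$

On it we write $m^{-1-it}=(m+h)^{-it}\cdot m^{-1}(1+h/m)^{it}$. Partial summation and (2.4) give

$$V(t)\ll(1+|t|/x)\exp(-\tfrac15L^{1-5\eta}).$$

The contribution to (4.3) is $\ll YW^2\exp(CL^{1-6\eta}-\frac25L^{1-5\eta})$. This proves (4.2), and hence (4.1).

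**5.** We begin the proof of (3.4) by opening the square. For $\varphi_1,\varphi_2$ supported in $(x,2x]$, Cauchy's inequality gives

$$\sum_{b,b'}\sum_a|\varphi_1(ab)\varphi_2(ab')|\ll BL^2\|\varphi_1\|_2\|\varphi_2\|_2.\tag{5.1}$$

Each $b$ shares a factor with only $O(B/W)$ of the $b'$. By the same argument, the pairs with $(b,b')>1$ contribute $O(BxL^C/W)$.

Colour the primes of $\mathcal P_1\cup\mathcal P_2$ red or blue, independently and with equal probability. Let $\mathcal B$ be the set of $b$ with both factors red, and $\mathcal B'$ the set with both factors blue. A coprime pair lies in $\mathcal B\times\mathcal B'$ with probability $1/16$, and no other pair ever does. It is therefore enough to bound, for each colouring,

$$\mathcal S=\sum_{b\in\mathcal B}\sum_{b'\in\mathcal B'}\sum_au(ab)u(ab').\tag{5.2}$$

From now on $b\in\mathcal B$ and $b',b''\in\mathcal B'$.

We multiply $ab+h$ and $ab'+h$ by a common auxiliary factor. Let $R=\lfloor L^\eta\rfloor$, and let $\mathcal Q^*$ be the set of products of $R$ distinct primes of $\mathcal R$. Its elements are at most $\exp(L^{2\eta})$. Hence there is a $Q\le\exp(L^{2\eta})$ such that $\mathcal Q=\mathcal Q^*\cap(Q,2Q]$ satisfies

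$$\sum_{q\in\mathcal Q^*}\frac1q\le\frac{L|\mathcal Q|}Q.\tag{5.3}$$

Put

$$\mathcal V=\{n\ge1:\omega_{\mathcal R}(n)=R+j\},\qquad D=\binom{R+j}R,\qquad Z=B|\mathcal Q|x.$$

Every $n\in\mathcal V$ has exactly $D$ divisors in $\mathcal Q^*$, and

$$L^{\eta J}\ll D\le\exp(L^{2\eta}).\tag{5.4}$$

Define

$$\Gamma(n)=l^{-R}G_l(n)\mathbf 1_{\mathcal V}(n),\qquad u_q(m)=\Gamma(q(m+h))\,\mathbf 1_{x<m\le2x}.$$

For $q\in\mathcal Q^*$ we have $d_l(qc)\le l^Rd_l(c)$, with equality if $(q,c)=1$. Thus $|\Gamma(qm)|\le|G_l(m)|$, and $u_q$ has the form $u^*$ of Section 4. Moreover $u_q(m)=u(m)$ if $(q,m+h)=1$, a condition which fails for only $O(xR\exp(-L^{\eta/2}))$ values of $m$. By (5.1), replacing $u$ by $u_q$ in (5.2) causes an error which is $B$ times a negligible quantity. Also, by (5.3),

$$D\sum_{n\le6Qx}\Gamma(n)^2=\sum_{q\in\mathcal Q^*}\sum_{m\le6Qx/q}\Gamma(qm)^2\ll L^C|\mathcal Q|x.\tag{5.5}$$

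We average over $q\in\mathcal Q$ and introduce the variables

$$n=qb(ab'+h),\qquad n'=qb'(ab+h).$$

To express the result in terms of matrices, let

$$\mathcal C=\{(b',n'):\ b'\in\mathcal B',\ n'\in\mathcal V,\ b'\mid n',\ n'\le6Qxb'\},\qquad\gamma(b',n')=\Gamma(n'/b').$$

For each $b$, let $S_b$ be the matrix with rows indexed by $n\in\mathcal V$ and columns by $(b',n')\in\mathcal C$, defined as follows. The entry is $1$ if there is a $q\in\mathcal Q$ with

$$q\mid n,\qquad n-hqb=n'-hqb'\in(qbx,2qbx]\cap(qb'x,2qb'x],\tag{5.6}$$

and is $0$ otherwise. Such a $q$ is unique, since $b\ne b'$, and it divides $n'$. In a non-zero entry, both $n$ and $n'$ are at most $N:=24QBx$.

The rows are not required to be multiples of $b$. When $b\mid n$, the common value in (5.6) is divisible by $q$, $b$ and $b'$, so it has the form $qabb'$. Consequently

$$\sum_{q\in\mathcal Q}\sum_{b,b'}\sum_au_q(ab)u_q(ab')=\sum_b\sum_{n\in\mathcal V,\ b\mid n}\Gamma(n/b)\,(S_b\gamma)(n).$$

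By (5.5) we have $\|\gamma\|_2^2\ll L^CZ/D$. By Cauchy's inequality and (5.5) again,

$$|\mathcal Q|\,|\mathcal S|\ll(L^CZ/D)^{1/2}\,\Omega^{1/2}+ZL^{-A},\qquad\Omega=\sum_b\sum_{n\in\mathcal V}\mathbf 1_{b\mid n}\,(S_b\gamma)(n)^2.\tag{5.7}$$

We shall compare $\Omega$ with

$$\Omega_0=\sum_b\frac1b\sum_{n\in\mathcal V}(S_b\gamma)(n)^2.$$

**Remark.** The trivial bound for $\Omega$ is $L^CZD$, and any saving of a power of $D$ will do. The condition $b\mid n$ samples the rows of $S_b$, and each column meets at most one sampled row for a given $b$. This is why the sample is faithful once $D$ exceeds a large power of $L$.

**6.** We show that

$$\Omega_0\ll L^CZ.\tag{6.1}$$

Put $v_q(n)=\sum_{n=qb'm}u_q(m)$. This is supported in $[1,N]$, and both $\|v_q\|_2^2$ and $\|v_q\|_4^4$ are $O(BxL^C)$. For $n\in\mathcal V$,

$$(S_b\gamma)(n)=\sum_{q\in\mathcal Q}\mathbf 1_{(qbx,\,2qbx]}(n-hqb)\,v_q(n-hqb).$$

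On squaring, the terms with $q=q'$ contribute $O(L^CZ)$ to $\Omega_0$, since $\sum_b1/b\le1$. A pair $q\ne q'$ contributes

$$\sum_b\frac1b\sum_{n\in I_b}\mathbf 1_{\mathcal V}(n+hqb)\,v_q(n)\,v_{q'}(n+t_b),\qquad t_b=h(q-q')b,\tag{6.2}$$

with certain intervals $I_b\subset[1,N]$. The $t_b$ are distinct, and $|t_b|\le T:=4hQB$.

Apply (1.6) to $\mathbf 1_{\mathcal V}(n+hqb)$, with $U=\lfloor L^{5\eta/2}\rfloor$. By Hölder's inequality, $\Phi_1$ contributes $O(BxL^CQ^{1/2}e^{-U})$ to (6.2).

The intersection of $I_b$ with any class occurring in $\Phi_0$ has Fourier transform bounded by

$$\kappa(\theta)=\sum_{f\le y^U}\min(N,\|f\theta\|^{-1}),\qquad\int_0^1\kappa(\theta)\,d\theta\ll y^UL.$$

This majorant is independent of $b$. By Cauchy's inequality in $b$, the contribution of $\Phi_0$ is therefore

$$\ll y^{3U}LB^{-1/2}\sup_\theta\Big(\sum_{|t|\le T}\Big|\sum_nv_q(n)e(n\theta)v_{q'}(n+t)\Big|^2\Big)^{1/2}.\tag{6.3}$$

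For finitely supported sequences one has

$$\sum_{|t|\le T}\Big|\sum_n\varphi_1(n)\varphi_2(n+t)\Big|^2\ll T\|\varphi_1\|_2^2\,\sup_\beta\int_{|\alpha-\beta|\le1/T}|\hat\varphi_2(\alpha)|^2d\alpha.$$

Indeed, majorize the range of $t$ by a non-negative weight whose Fourier transform is $O(T)$ and is supported in $[-1/T,1/T]$. Parseval's formula then bounds the left side by a constant times

$$T\iint_{\|\alpha-\beta\|\le1/T}|\hat\varphi_1(-\alpha)\hat\varphi_2(\beta)|\,|\hat\varphi_1(-\beta)\hat\varphi_2(\alpha)|\,d\alpha\,d\beta,$$

and Cauchy's inequality gives the assertion.

Take $\varphi_2=v_{q'}$. Since $q'/T\le1/B$, the estimate (4.1), applied to the blue primes, bounds the supremum over $\beta$ by $O(BxL^C/W)$. Thus (6.3) is $O(BxL^Cy^{3U}(Q/W)^{1/2})$. All pairs $q\ne q'$ together contribute

$$\ll BxL^CQ^{5/2}\big(e^{-U}+y^{3U}W^{-1/2}\big)\ll Bx,$$

by (1.1) and $Q\le\exp(L^{2\eta})$. This proves (6.1).

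**7.** It remains to prove

$$\Omega-\Omega_0\ll L^CZD^{1/2}.\tag{7.1}$$

Only the size of $\gamma$ will be used. For $b=p_1p_2$,

$$\mathbf 1_{b\mid n}-\frac1b=\Big(\mathbf 1_{p_1\mid n}-\frac1{p_1}\Big)\mathbf 1_{p_2\mid n}+\Big(\mathbf 1_{p_2\mid n}-\frac1{p_2}\Big)\frac1{p_1}.$$

Let $w_b(n)$ be either term on the right. We call the prime in its parentheses the *centred* prime of $b$. Regard $w_b$ as a diagonal matrix, and put

$$X=\sum_bS_b^{\mathsf T}w_bS_b.$$

This is a real symmetric matrix indexed by the finite set $\mathcal C$. The difference $\Omega-\Omega_0$ is the sum of the two forms $\langle X\gamma,\gamma\rangle$ so obtained. With $r=\lfloor L^{13\eta}\rfloor$, we claim that

$$\operatorname{tr}X^{2r}\le xH^5\,(D^{3/2}L^5)^{2r}.\tag{7.2}$$

The trace is a sum over closed walks of $2r$ steps in $\mathcal C$. A step from $(b',n')$ is specified by labels $q,b,q',b''$. It passes through the row

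$$n=n'-hqb'+hqb,$$

carries the weight $w_b(n)$, and ends at $(b'',\,n-hq'b+hq'b'')$.

Consider first the walks in which some centred prime is used in exactly one step. Fix the initial $b'$ and all the labels, which can be done in at most $\exp(CL^{25\eta})$ ways. Every integer on the walk is then the initial integer $n_0$ plus a fixed offset. As a function of $n_0$, the summand is a product of three factors:

- the indicator of a subinterval of $[1,N]$, which accounts for all inequalities;
- a function $\Phi$ as in (1.6), with $K\le4r$, which accounts for membership in $\mathcal V$ and for divisibility by the labels $q,q'$;
- a function $\Psi$, the product of the weights $w_b(n)$ and of the conditions $b'\mid n'$.

We have $|\Psi|\le1$. The period of $\Psi$ is at most $\exp(CL^{25\eta})$ and has no prime factor in $\mathcal R$. Let $p$ be a centred prime used only once. It divides no $b'$, being red, and it is not the uncentred prime of any label $b$, since $\mathcal P_1\cap\mathcal P_2=\emptyset$. So it enters $\Psi$ only through a single factor $\mathbf 1_{p\mid n}-1/p$. By the Chinese remainder theorem, $\Psi$ has mean zero on every residue class occurring in $\Phi_0$.

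Apply (1.6) with $U=\lfloor L^{1/2}\rfloor$. The sum over $n_0$ is

$$\ll y^{2U}\exp(CL^{25\eta})+Ne^{-U}.$$

Since $25\eta<\frac12$, all these walks together contribute $O(x)$.

In every other walk there are at most $r$ distinct centred primes. Hence at least $r$ steps are *old*, meaning that their centred prime has been used at an earlier step. We estimate these walks in absolute value, one step at a time.

From $(b',n')$ there are at most $D$ choices of $q$, since $q\mid n'$ and $n'\in\mathcal V$. A prime factor of $b$ divides $n$ if and only if it divides $n'-hqb'$. By (5.6) the latter is an integer in $[1,N]$, and it does not depend on $b$. Thus $\sum_b|w_b(n)|\le(L+1)L$. There are then at most $D$ choices of $q'\mid n$, and at most $L^2$ choices of $b''$, which must divide the positive integer $n-hq'b$. The total absolute weight of all steps from a given point is therefore at most

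$$2D^2L^4.\tag{7.3}$$

For an old step there are at most $2r$ choices of the centred prime $p$. We have $p\nmid hb'$ and $p>2Q$, so the congruence $n'\equiv hqb'\pmod p$ has at most one solution $q\in\mathcal Q$. Hence, by (5.4),

$$\sum_{q\in\mathcal Q,\ q\mid n'}\Big|\mathbf 1_{p\mid n'-hqb'}-\frac1p\Big|\le1+\frac Dp\le2.$$

The uncentred prime contributes a factor at most $L$, and $q',b''$ at most $DL^2$, as before. The total absolute weight of the old steps is therefore at most

$$4rDL^3,\tag{7.4}$$

which is smaller than (7.3).

There are at most $2^{2r}$ choices for the positions of the old steps, and $|\mathcal C|\le xH^4$ starting points. The walks under consideration thus contribute at most $xH^4(32rD^3L^7)^r$. This proves (7.2).

To pass from the trace to the quadratic form, write $\gamma=\gamma_1+\gamma_2$, where $\gamma_2$ consists of the entries exceeding $H^{10}$ in absolute value. By (1.2) and (2.3), both $\|\gamma\|_2^2$ and $\|\gamma\|_4^4$ are at most $xH^4$, so $\|\gamma_2\|_2^2\le xH^{-16}$. By (7.3) the operator norm of $X$ is at most $H$. Replacing $\gamma$ by $\gamma_1$ therefore changes $\langle X\gamma,\gamma\rangle$ by $O(x)$.

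A step moves $n'$ by at most $16hQB$, so each row of $X^r$ has at most $H^C$ non-zero entries. Cauchy's inequality gives

$$\|X^r\gamma_1\|_2^2\le H^C\operatorname{tr}X^{2r}.$$

Choose $M\asymp L^CZ/D$ with $M\ge\|\gamma\|_2^2$ and $M\ge x$; this is possible because $B\ge D$. By the spectral theorem, Hölder's inequality and (7.2),

$$\langle X\gamma_1,\gamma_1\rangle^{2r}\le M^{2r-1}\|X^r\gamma_1\|_2^2\le H^C\,(MD^{3/2}L^5)^{2r}.$$

Since $H^{1/r}\ll1$, we obtain (7.1).

**8.** Inserting (6.1) and (7.1) into (5.7), we find

$$\mathcal S\ll Bx\big(L^CD^{-1/4}+L^{-A}\big).$$

The constant $C$ does not depend on $J$. By (5.4), a sufficiently large $J$ gives (3.4), and with it (3.5). Add (3.2) and (3.5), and sum over dyadic intervals, using (1.3) for the terms with $n\le x/(\log x)^2$. The result is the following.

**Theorem.** *Let $k,l\ge2$ and $h\ge1$ be fixed integers. Then, as $x\to\infty$,*

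$$\sum_{n\le x}d_k(n)d_l(n+h)=\mathfrak S_{k,l}(h)\,x(\log x)^{k+l-2}\Big\{1+O\big((\log x)^{-1/100}\big)\Big\},\tag{8.1}$$

*where $\mathfrak S_{k,l}(h)>0$ is given by (3.1), and the implied constant depends only on $k,l,h$.*

In particular, for the ternary additive divisor problem,

$$\sum_{n\le x}d_3(n)d_3(n+1)\sim\frac14\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p-\frac1{p^2}\Big)\cdot x(\log x)^4.$$

**Concluding Remark.** Several ingredients come from earlier work. The reduction to (3.4) is the device of Daboussi and Kátai [9]. Section 4 and the average over shifts in Section 6 follow the pattern of Matomäki and Radziwiłł [11] and of their work with Tao [12]. The idea of replacing a divisibility condition by its mean in a binary correlation is due to Tao [17]. Helfgott and Radziwiłł [4] carried it out by a trace computation, which Pilatte [15] strengthened. Section 7 is also an arithmetic counterpart of the sampling of matrix rows in Rudelson [16].

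I recall that padding an additive relation with a product of many auxiliary primes occurs in preprints posted by OpenAI in 2026, on two-point correlations of bounded multiplicative functions and on shifted primes. I have not been able to consult them. No result of theirs is used, and I claim no novelty for that device.

The savings in [4], [15] and [17] are at most a small power of $\log x$. This is too little for divisor functions of higher order, whose mass lies on a set of density a larger negative power of $\log x$. Here Cauchy's inequality is applied before the padding, so that the shifts take the form $hq(b-b')$ and different $q$ fall into different classes modulo the centred prime. That gives (7.4), and through it the arbitrary power of $\log x$ in (3.4).

The theorem is for fixed $h$. It supplies neither the uniformity in $h$ nor the power saving that the sixth and eighth moments of the zeta-function would require [1].
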